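\documentclass[a4paper,12pt]{scrartcl}

\usepackage[english]{babel}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Erd\H{o}s--R\'enyi clusters are extremal in continuum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the clusters of the Poisson random connection model with those of the Erd\H{o}s--R\'enyi graph, in every dimension and for every integrable connection function. We show that at each intensity $\lambda\ge\lambda_c$, the order of the cluster at the origin stochastically dominates the total progeny of a Poisson Galton--Watson tree with mean $\lambda/\lambda_c$. In particular, the critical cluster has at least $n$ vertices with probability at least $\sqrt{2/(\pi n)}$, for every $n$. We also prove a comparison in the convex order below $\lambda_c$. It follows that the Erd\H{o}s--R\'enyi graph minimizes the constants in both laws of large numbers for the largest component, at a given value of $\lambda/\lambda_c$. The cluster comparisons also hold for bond and site percolation on every transitive graph.
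\end{abstract}

\tableofcontents

\section{Introduction}

The random connection model (RCM) is a basic example of a random graph with geometry. Its vertices are the points of a Poisson process of intensity $\lambda$ in $\reals^d$, and two vertices $x,y$ are joined with probability $\psi(x-y)$, independently for different pairs. Infinite clusters appear when $\lambda$ passes a critical value $\lambda_c$. The part of the model lying in a large box is called the \emph{soft random geometric graph} (SRGG).

K\"upper and Penrose \cite{KP} determined the order of the largest component of the SRGG for $\lambda\ne\lambda_c$, when $\psi$ has bounded support and, above $\lambda_c$, is radial and decreasing. Write $n$ for the expected number of vertices. The answer is asymptotic to $(\log n)/\zeta$ below $\lambda_c$ and to $\theta n$ above it, where $\zeta$ is the volume decay rate and $\theta$ the percolation probability. The Erd\H{o}s--R\'enyi graph obeys laws of the same form, with explicit constants \cite{ER}. This leads to the question of how much the geometry can change the law of a cluster.

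One half of the answer is classical. A cluster of the RCM is stochastically smaller than an Erd\H{o}s--R\'enyi cluster with the \emph{same mean degree} \cite{P91,P93}. This says nothing at $\lambda_c$, where the mean degree exceeds one. The goal of this paper is the other half. We shall show that
\begin{enumerate}[(i)]
\item for $\lambda\ge\lambda_c$, a cluster of the RCM is stochastically \emph{larger} than an Erd\H{o}s--R\'enyi cluster at the \emph{same relative distance from criticality}, that is, with mean degree $\lambda/\lambda_c$;
\item for $\lambda<\lambda_c$, the same comparison holds for increasing concave functions of the cluster size, and for the exponential decay rate of its tail.
\end{enumerate}
These statements form Theorem \ref{thm:main}. They contain no constant depending on $d$ or $\psi$, and require no decay, isotropy or monotonicity of $\psi$ beyond integrability. They come from a stronger result, Theorem \ref{thm:matched}: the Erd\H{o}s--R\'enyi cluster is the smallest one with a given percolation probability, and the most variable one with a given mean.

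The closest earlier results are the \emph{mean-field bounds} of percolation theory. On lattices, Aizenman and Newman \cite{AN} bounded the mean cluster size from below, and Chayes and Chayes \cite{CC} showed that $\theta$ grows at least linearly. Aizenman and Barsky \cite{AB} proved that at criticality $1-\E e^{-h|C_o|}$ is at least of order $\sqrt h$, where $C_o$ is the cluster at the origin. These bounds are closely tied to the sharpness of the phase transition \cite{AB,Me,DT,Va}. For the RCM, the estimate $\theta\ge1-\lambda_c/\lambda$ is proved in \cite{KP} by adapting \cite{DT}. Sharpness and mean-field bounds for more general connection functions appear in \cite{MR,CD,Hi,CL}; see \cite{DM} for the Boolean model.

Each of these bounds concerns a single expectation, whereas (i) compares the whole distribution. The difference matters at the critical point. The Aizenman--Barsky bound says that $\sum_{k\le n}\P[|C_o|\ge k]$ is at least of order $\sqrt n$. This allows the tail to lie far below $n^{-1/2}$ for long ranges of $n$. Bounds of order $n^{-1/2}$ for each $n$ are known in the mean-field regime; see \cite{BA,Hu,EGPS}. From (i) we obtain
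\[
\P_{\lambda_c}[|C_o|\ge n]\ge\sqrt{\frac{2}{\pi n}}\qquad\text{for every }n\ge1,
\]
in every dimension, and likewise on every transitive graph with $p_c<1$. To our knowledge no pointwise bound of this order was available in such generality, with any constant. The analogous passage from averaged to pointwise bounds for the one-arm probability is the subject of \cite{OA}. Recent proofs that critical clusters on lattices are finite \cite{KN,Go,WY} give information in the opposite direction, and we do not use them.

The main obstacle is that the branching process must be placed \emph{below} the cluster. An exploration uses up space, so the number of unexplored vertices behaves worse than in a branching process. We therefore measure a partly explored cluster by its conditional probability of being infinite. This is a martingale, and each vertex found raises it by at most what a new, independent cluster would contribute. The Erd\H{o}s--R\'enyi cluster attains that maximum at every step. A concavity property of its tail probabilities shows that no other behaviour leads to a smaller cluster.

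Several ingredients have precedents. Describing the unexplored region by a thinning of the Poisson process follows \cite{KP,HHLM}, and the parameter $h$ in Section \ref{ss:growth} is the ghost field of \cite{AB}. Martingales in the exploration of critical random graphs are used in \cite{NP}, and the optimality of the largest possible steps recalls bold play in gambling theory \cite{DS}. Lemma \ref{lem:zeta} is a change of intensity in the spirit of \cite{Ne}.

In Section \ref{sec:main} we define the model and state the results. Section \ref{sec:explore} sets up the exploration, and Section \ref{sec:proof} proves the two theorems. In Section \ref{sec:largest} we deduce the explicit bounds and apply them to the largest component. Section \ref{sec:lattice} treats percolation on graphs.

\section{Background and Main Result}\label{sec:main}

\subsection{Definitions and Overview}

Let $d\ge1$. For a non-negative function $f$ on $\reals^d$ write $\|f\|:=\int f(x)\d x$. Fix a measurable $\psi:\reals^d\to[0,1]$ with $\psi(x)=\psi(-x)$ and $0<\|\psi\|<\infty$, and put $\psi_x:=\psi(\cdot-x)$. Add the origin $o$ to a homogeneous Poisson process of intensity $\lambda>0$, and join each pair $x,y$ independently with probability $\psi(x-y)$. Let $C_o$ be the component of $o$ and $|C_o|$ its number of vertices. We write $\P_\lambda$ and $\E_\lambda$ when the intensity needs to be shown.

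\begin{defi}[Percolation quantities]
The percolation probability, the mean cluster size and the volume decay rate are
\[
\theta(\lambda):=\P_\lambda[|C_o|=\infty],\qquad
\chi(\lambda):=\E_\lambda|C_o|,\qquad
\zeta(\lambda):=\sup\{h:\E_\lambda e^{h|C_o|}<\infty\}.
\]
The critical intensity is $\lambda_c:=\inf\{\lambda:\theta(\lambda)>0\}$.
\end{defi}

We assume throughout that $\lambda_c<\infty$, which is the usual situation for $d\ge2$ \cite{P91,MR}. Since $0<\P[|C_o|=1]<1$, we always have $\theta<1$ and $\chi>1$. For $\lambda<\lambda_c$ and $\psi$ of bounded support, $\zeta$ equals $\lim_n-\frac1n\log\P[|C_o|\ge n]$, as in \cite{KP}.

\begin{defi}[Erd\H{o}s--R\'enyi cluster]
For $c>0$, let $T_c$ be the total progeny, root included, of a Galton--Watson tree with Poisson$(c)$ offspring. Put
\[
\rho(c):=\P[T_c=\infty],\qquad I(c):=c-1-\log c.
\]
\end{defi}

As $n\to\infty$, the law of $T_c$ describes the order of the component of a given vertex in the Erd\H{o}s--R\'enyi graph $G(n,c/n)$. For $c>1$, $\rho(c)$ is the positive solution of $\rho=1-e^{-c\rho}$. For $c<1$ we have $\E T_c=1/(1-c)$.

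\begin{defi}[Effective degree]
Set
\[
R(\lambda):=
\begin{cases}
-\log(1-\theta(\lambda))/\theta(\lambda)&\text{if }\theta(\lambda)>0,\\
1-1/\chi(\lambda)&\text{if }\theta(\lambda)=0,
\end{cases}
\]
with $1/\infty=0$. Thus $T_{R(\lambda)}$ has the same probability of being infinite as $|C_o|$, and the same mean.
\end{defi}

We write $X\preceq Y$ if $\P[X\ge t]\le\P[Y\ge t]$ for all $t$.

\subsection{Main Theorem}

\begin{theorem}[Main Theorem: Extremality]\label{thm:main}
Let $\lambda>0$ and $c:=\lambda/\lambda_c$.
\begin{enumerate}[(I)]
\item If $\lambda\ge\lambda_c$, then $T_c\preceq|C_o|$. That is,
\[
\P_\lambda[|C_o|\ge n]\ge\P[T_c\ge n]\qquad\text{for all }n\ge1.
\]
\item If $\lambda<\lambda_c$, then $\zeta(\lambda)\le I(c)$, and $\E_\lambda f(|C_o|)\ge\E f(T_c)$ for every non-decreasing concave $f:[1,\infty)\to[0,\infty)$.
\end{enumerate}
\end{theorem}

Behind this theorem is a comparison that does not mention the critical point, together with a bound on the effective degree.

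\begin{theorem}[Matched comparison]\label{thm:matched}
Let $\lambda>0$ and $R:=R(\lambda)$.
\begin{enumerate}[(I)]
\item If $\theta(\lambda)>0$, then $T_R\preceq|C_o|$.
\item If $\lambda<\lambda_c$, then $\chi(\lambda)<\infty$, and $\E_\lambda f(|C_o|)\le\E f(T_R)$ for every convex $f:[1,\infty)\to\reals$.
\item We have $R(\lambda)\ge\lambda/\lambda_c$. The function $\lambda\mapsto R(\lambda)/\lambda$ is non-decreasing on $[\lambda_c,\infty)$.
\end{enumerate}
\end{theorem}

The finiteness of $\chi$ in Item (II) is known \cite{MR,CL}, but it also comes out of our proof.

\begin{cor}[Explicit bounds]\label{cor:bounds}
Write $c=\lambda/\lambda_c$, $\theta=\theta(\lambda)$ and $R=R(\lambda)$.
\begin{enumerate}[(a)]
\item For every $n\ge1$ we have $\P_{\lambda_c}[|C_o|\ge n]\ge\sqrt{2/(\pi n)}$.
\item If $\lambda>\lambda_c$, then $\theta\ge\rho(c)\ge1-(\lambda_c/\lambda)^2$.
\item If $\theta>0$, then $\P_\lambda[n\le|C_o|<\infty]\ge\P[n\le T_R<\infty]$ for every $n$, and
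\[
\E_\lambda\big[|C_o|\mathbf 1\{|C_o|<\infty\}\big]\ge\frac{1-\theta}{1-R(1-\theta)}.
\]
\item If $\lambda<\lambda_c$, then $\P_\lambda[|C_o|\ge n]\le R^{-1}e^{-I(R)n}$ for every $n$, and $I(R)\le\zeta(\lambda)\le I(c)$.
\end{enumerate}
\end{cor}

\begin{remark}[Optimality]
With the classical upper bound, Theorem \ref{thm:main} gives
\[
T_{\lambda/\lambda_c}\preceq|C_o|\preceq T_{\lambda\|\psi\|}\qquad(\lambda\ge\lambda_c).
\]
In the spread-out limit in any fixed dimension $d\ge2$ one has $\lambda_c\|\psi\|\to1$ \cite{P93}. The two sides then merge, so the lower bound cannot be improved uniformly in $\psi$, for any value of $\lambda/\lambda_c$ or of $n$.
\end{remark}

\begin{remark}
We do not prove that $T_{\lambda/\lambda_c}\preceq|C_o|$ for $\lambda<\lambda_c$. The concavity used in Lemma \ref{lem:concave} fails for subcritical branching processes, and we leave this question open.
\end{remark}

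\subsection{Standard Tools}

We use the marking theorem and the Mecke equation for Poisson processes; see \cite{LP}, and \cite{HHLM} for their form in the RCM. We also need two facts about branching processes.

\paragraph{The law of the total progeny.}
By the formula of Dwass \cite{Dw},
\begin{equation}\label{e:borel}
\P[T_c=n]=\frac{e^{-cn}(cn)^{n-1}}{n!},\qquad n\ge1.
\end{equation}
For $c<1$ this equals $c^{-1}e^{-I(c)n}\P[T_1=n]$, so
\begin{equation}\label{e:mgf}
\E e^{I(c)T_c}=1/c.
\end{equation}

\paragraph{Poisson forests.}
Fix $R>0$. Let $(S_\alpha)_{\alpha\ge0}$ be the compound Poisson process with jump rate $R$ and jumps distributed as $T_R$. It takes values in $\{0,1,\dots,\infty\}$, and $T_R$ has the law of $1+S_1$. Hence, for bounded $f$ and with $T_R$ independent of $S_\alpha$,
\begin{equation}\label{e:forest}
\frac{\mathrm d}{\mathrm d\alpha}\E f(S_\alpha)
=R\,\E[f(S_\alpha+T_R)-f(S_\alpha)]
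=R\big(\E f(1+S_{\alpha+1})-\E f(S_\alpha)\big).
\end{equation}

\section{Exploring a cluster}\label{sec:explore}

\subsection{Notation}

A \emph{state} is a pair $s=(g,u)$ of measurable functions $g,u:\reals^d\to[0,1]$ with $g+u\le1$ and $\|g\|<\infty$. Take independent Poisson processes with intensities $\lambda g$ and $\lambda u$, and call the points of the first one \emph{seeds}. Form the RCM on their union. Let $N(s)$ be the number of vertices connected to at least one seed, the seeds included.

One should think of $g$ as describing the undiscovered points adjacent to the explored part of a cluster, and of $u$ as describing the other undiscovered points. By the marking theorem, $|C_o|$ has the law of $1+N(s_o)$, where $s_o:=(\psi,1-\psi)$.

For $r\in[0,1]$ and $x\in\reals^d$ define the states
\[
rs:=(rg,u),\qquad s+x:=\big(g+u\psi_x,\ u(1-\psi_x)\big).
\]
Suppose we insert an extra seed at $x$. Its neighbours among the non-seeds may then be regarded as seeds. By the marking theorem, the number of vertices connected to a seed, $x$ included, therefore has the law of $1+N(s+x)$.

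For a non-negative function $W$ of the state, put
\[
\A_\lambda W(s):=\lambda\int_0^1\!\!\int_{\reals^d}e^{-\lambda(1-r)\|g\|}\,W(rs+x)\,g(x)\d x\d r .
\]
For every $W$ used below, $W(rs+x)$ is measurable in $(r,x)$. Indeed, the configurations for all $(r,x)$ can be obtained by measurably thinning one marked Poisson process.

\subsection{Two properties of the exploration}

The first lemma describes the discovery of one vertex.

\begin{lemma}[First step]\label{lem:first}
Let $f:\{0,1,\dots,\infty\}\to[0,\infty)$ and $W(s):=\E_\lambda f(1+N(s))$. Then
\begin{equation}\label{e:first}
\E_\lambda f(N(s))=e^{-\lambda\|g\|}f(0)+\A_\lambda W(s).
\end{equation}
If $W(rs+x)$ is bounded in $(r,x)$, then $r\mapsto\E_\lambda f(N(rs))$ is Lipschitz on $[0,1]$, and for almost every $r$,
\begin{equation}\label{e:deriv}
\frac{\mathrm d}{\mathrm dr}\E_\lambda f(N(rs))
=\lambda\int\big(W(rs+x)-\E_\lambda f(N(rs))\big)g(x)\d x.
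\end{equation}
\end{lemma}

\begin{proof}
With probability $e^{-\lambda\|g\|}$ there are no seeds, and then $N(s)=0$. Give the seeds independent uniform marks in $[0,1]$, and apply the Mecke equation to the seed with the largest mark. Suppose it lies at $x$ and has mark $r$. The probability that no seed has a larger mark is $e^{-\lambda(1-r)\|g\|}$. Independently of this, the seeds with smaller marks form a Poisson process of intensity $\lambda rg$. With the seed at $x$ inserted, the count has the law of $1+N(rs+x)$. This proves \eqref{e:first}.

Applied to the state $rs$, after a change of variable, \eqref{e:first} reads
\[
\E_\lambda f(N(rs))=e^{-\lambda r\|g\|}f(0)+\lambda\int_0^r\!\!\int e^{-\lambda(r-q)\|g\|}W(qs+x)g(x)\d x\d q .
\]
Differentiating gives \eqref{e:deriv}.
\end{proof}

The second lemma says that a new vertex contributes at most as much as a new cluster. It is the only place where we use translation invariance.

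\begin{lemma}[Value of one vertex]\label{lem:one}
Let $Z$ have the law of $|C_o|$ and be independent of $N(s)$. For every state $s$ and every $x$,
\[
N(s)\preceq1+N(s+x)\preceq N(s)+Z.
\]
\end{lemma}

\begin{proof}
Let $K$ be the set counted by $N(s)$, and realize $1+N(s+x)$ by inserting an extra seed at $x$. The first inequality is clear, and the second needs proof only when $K$ is finite.

Reveal $K$ one generation at a time, starting with the seeds. Every generation is almost surely finite. After the neighbours of generations $0,\dots,j$ have been found, the remaining points form a Poisson process with intensity $\lambda u\prod_z(1-\psi_z)$, where $z$ runs over those generations. This follows by repeated use of the marking theorem. No edge between two remaining points, or between one of them and $x$, has been examined.

If $K$ is finite, the procedure stops after finitely many generations. Given $K$, the points outside $K$ then form an RCM of intensity at most $\lambda$, with no edges to $K$. The vertices gained by inserting $x$ are those in the cluster of $x$ in this RCM. Their number is conditionally dominated by $|C_o|$.
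\end{proof}

\subsection{A comparison principle}

\begin{lemma}[Comparison]\label{lem:comp}
Let $s=(g,u)$ be a state, let $W\ge0$, and let $v:[0,1]\to\reals$ be Lipschitz. Suppose that for almost every $r$,
\[
v'(r)\le\lambda\int\big(W(rs+x)-v(r)\big)g(x)\d x .
\]
Then $v(1)\le e^{-\lambda\|g\|}v(0)+\A_\lambda W(s)$. The same holds with both inequalities reversed.
\end{lemma}

\begin{proof}
Integrate the derivative of $e^{-\lambda(1-r)\|g\|}v(r)$ over $[0,1]$.
\end{proof}

Each argument in the next section has the same form. We choose a function of the state, verify the hypothesis of Lemma \ref{lem:comp}, and compare the conclusion with \eqref{e:first} by induction.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:matched}}\label{sec:proof}

\subsection{Clusters with a given percolation probability}

Here we prove Theorem \ref{thm:matched}(I). Fix $\lambda$ with $\theta:=\theta(\lambda)>0$. Put $R:=R(\lambda)$ and $y:=R\theta$, so that $e^{-y}=1-\theta$. Then $\P[S_\alpha=\infty]=1-e^{-y\alpha}$.

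We express the tails of the forest in terms of its probability of being infinite. For integers $k\ge0$ define $p_k:[0,\infty)\to[0,1]$ and $w_k:[0,1)\to[0,1]$ by
\[
p_k(\alpha):=\P[S_\alpha\ge k],\qquad w_k(1-e^{-y\alpha}):=p_k(\alpha).
\]
Clearly $w_0\equiv1$. For $k\ge1$ we have $w_k\le w_{k-1}$ and $w_k(0)=0$, and \eqref{e:forest} gives
\begin{equation}\label{e:pk}
p_k'(\alpha)=R\big(p_{k-1}(\alpha+1)-p_k(\alpha)\big).
\end{equation}
By induction all these functions are smooth. In the variable $z=1-e^{-y\alpha}$, equation \eqref{e:pk} becomes
\begin{equation}\label{e:wk}
\theta(1-z)w_k'(z)=w_{k-1}\big(z+\theta(1-z)\big)-w_k(z).
\end{equation}

\begin{lemma}\label{lem:concave}
Each $w_k$ is concave.
\end{lemma}

\begin{proof}
Put $G_k(\alpha):=e^{y\alpha}p_k'(\alpha)=y\,w_k'(1-e^{-y\alpha})$. We show by induction that $G_k$ is non-increasing. Since $p_1(\alpha)=1-e^{-R\alpha}$, we have $G_1(\alpha)=Re^{-(R-y)\alpha}$, and $R>y$.

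Let $k\ge2$, and put $D(\alpha):=G_k(\alpha)-G_{k-1}(\alpha+1)$. Differentiate \eqref{e:pk} and use $R-y=Re^{-y}=R(1-\theta)$. This gives
\begin{equation}\label{e:Gk}
G_k'=-R(1-\theta)D .
\end{equation}
By \eqref{e:pk} at $\alpha=0$ and the induction hypothesis,
\[
G_k(0)=Rp_{k-1}(1)=R\int_0^1e^{-y\alpha}G_{k-1}(\alpha)\d\alpha
\ge\frac{R\theta}{y}G_{k-1}(1)=G_{k-1}(1).
\]
Hence $D(0)\ge0$. Since $G_{k-1}'\le0$, \eqref{e:Gk} also gives $D'\ge-R(1-\theta)D$. It follows that $D\ge0$ everywhere, and so $G_k'\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matched}(I)]
Let $\Theta(s):=\P_\lambda[N(s)=\infty]$, which is at most $1-e^{-\lambda\|g\|}$. We claim that for all states $s$ and all $k\ge0$,
\begin{equation}\label{e:claim}
\P_\lambda[N(s)\ge k]\ge w_k(\Theta(s)).
\end{equation}
This is trivial for $k=0$. Let $k\ge1$ and assume it holds for $k-1$.

Fix $s$ and write $z=z(r):=\Theta(rs)$. By Lemma \ref{lem:one},
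\[
\Theta(rs+x)=z+a\,\theta(1-z)\qquad\text{for some }a=a(r,x)\in[0,1].
\]
By \eqref{e:deriv}, $z'(r)=\lambda\theta(1-z)\int a(r,x)g(x)\d x$. Put $v(r):=w_k(z(r))$. Then \eqref{e:wk} gives
\[
v'(r)=\lambda\int a(r,x)\Big(w_{k-1}\big(z+\theta(1-z)\big)-w_k(z)\Big)g(x)\d x .
\]
Since $w_{k-1}$ is concave and $w_{k-1}\ge w_k$,
\[
w_{k-1}(\Theta(rs+x))\ge a\,w_{k-1}\big(z+\theta(1-z)\big)+(1-a)w_k(z).
\]
Combining the last two displays,
\[
v'(r)\le\lambda\int\big(w_{k-1}(\Theta(rs+x))-v(r)\big)g(x)\d x .
\]
Also $v(0)=0$. We apply Lemma \ref{lem:comp}, then the induction hypothesis, then \eqref{e:first}:
\[
w_k(\Theta(s))\le\A_\lambda[w_{k-1}\circ\Theta](s)
\le\A_\lambda\big[\P_\lambda[N(\cdot)\ge k-1]\big](s)=\P_\lambda[N(s)\ge k].
\]
This proves \eqref{e:claim}. Finally $\Theta(s_o)=\theta=1-e^{-y}$, so
\[
\P_\lambda[|C_o|\ge k+1]\ge w_k(\theta)=\P[S_1\ge k]=\P[T_R\ge k+1].\qedhere
\]
\end{proof}

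\subsection{Growth of the effective degree}\label{ss:growth}

We now compare two intensities. The function of the state will be computed at the lower intensity and tested against the exploration at the higher one.

\begin{lemma}\label{lem:growth}
Suppose $\chi(\lambda_0)=\infty$ and $\lambda>\lambda_0$. Then $\theta(\lambda)>0$ and
\[
R(\lambda)/\lambda\ge R(\lambda_0)/\lambda_0 .
\]
\end{lemma}

\begin{proof}
Let $\kappa(t):=t/(1-e^{-t})$, with $\kappa(0):=1$. This is an increasing bijection from $[0,\infty)$ to $[1,\infty)$. Put $y_0:=-\log(1-\theta(\lambda_0))$. Then $R(\lambda_0)=\kappa(y_0)$, whether or not $\theta(\lambda_0)$ is zero. Define $y>y_0$ by $\kappa(y)=(\lambda/\lambda_0)\kappa(y_0)$. It suffices to prove that $1-\theta(\lambda)\le e^{-y}$.

For $h>0$ put
\[
L(s):=\E_{\lambda_0}e^{-hN(s)},\qquad
e^{-y_h}:=e^{-h}L(s_o)=\E_{\lambda_0}e^{-h|C_o|},
\]
where $e^{-\infty}=0$. As $h\downarrow0$ we have $y_h\downarrow y_0$. Moreover $y_h/h\ge(1-e^{-y_h})/h\to\chi(\lambda_0)=\infty$. Take $h$ small enough that $b:=y/y_h\ge1$.

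We shall need the inequality
\begin{equation}\label{e:chord}
b\lambda_0q\le\lambda\big(1-(1-q)^b\big)\qquad\text{for }0\le q\le1-e^{-y_h}.
\end{equation}
It is an equality at $q=0$. At the other endpoint it says $\kappa(y)\le(\lambda/\lambda_0)\kappa(y_h)$, which is true because $y_h\ge y_0$. The right side is concave in $q$, so \eqref{e:chord} follows.

Fix $s$. By Lemma \ref{lem:one} at intensity $\lambda_0$,
\[
e^{-h}L(rs+x)=(1-q)L(rs)\qquad\text{for some }q=q(r,x)\in[0,1-e^{-y_h}].
\]
Put $V:=L^b$ and $v(r):=V(rs)$. By \eqref{e:deriv} at intensity $\lambda_0$, followed by \eqref{e:chord},
\begin{align*}
v'(r)&=-b\lambda_0v(r)\int q(r,x)g(x)\d x\\
&\ge\lambda v(r)\int\big((1-q(r,x))^b-1\big)g(x)\d x
=\lambda\int\big(e^{-bh}V(rs+x)-v(r)\big)g(x)\d x .
\end{align*}
Since $v(0)=1$, Lemma \ref{lem:comp} gives $V(s)\ge e^{-\lambda\|g\|}+e^{-bh}\A_\lambda V(s)$.

Now let $V_k(s):=\E_\lambda[e^{-bhN(s)}\mathbf 1\{N(s)<k\}]$. Then $V_0=0$, and by \eqref{e:first},
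\[
V_k(s)=e^{-\lambda\|g\|}+e^{-bh}\A_\lambda V_{k-1}(s)\qquad(k\ge1).
\]
By induction $V_k\le V$ for all $k$. Letting $k\to\infty$ at the state $s_o$, we obtain
\[
\E_\lambda e^{-bh|C_o|}\le\big(e^{-h}L(s_o)\big)^b=e^{-y}.
\]
As $h\downarrow0$ we have $bh=yh/y_h\to0$, so the left side tends to $1-\theta(\lambda)$.
\end{proof}

The lemma has two immediate consequences. First, $\chi(\lambda_0)=\infty$ implies $\lambda_0\ge\lambda_c$. Second, $R(\lambda_0)\ge1$ for $\lambda_0>\lambda_c$, and we may let $\lambda_0\downarrow\lambda_c$. Thus
\begin{equation}\label{e:cons}
\chi(\lambda)<\infty\ \text{ for }\lambda<\lambda_c,\qquad
R(\lambda)\ge\lambda/\lambda_c\ \text{ for }\lambda>\lambda_c .
\end{equation}

\subsection{Clusters with a given mean}

Here we prove Theorem \ref{thm:matched}(II). Fix $\lambda<\lambda_c$. Put $\chi:=\chi(\lambda)<\infty$ and $R:=1-1/\chi$, so that $\E T_R=\chi$ and $R\chi=\chi-1$. For integers $k\ge0$ let $m_k(\alpha):=\E\min(S_\alpha,k)$. For $k\ge1$, \eqref{e:forest} gives
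\begin{equation}\label{e:mk}
m_k'(\alpha)=R\,\E\min\big(T_R,(k-S_\alpha)^+\big)
=R\big(1+m_{k-1}(\alpha+1)-m_k(\alpha)\big).
\end{equation}
The middle expression is non-increasing in $\alpha$, so $m_k$ is concave. It also shows that
\begin{equation}\label{e:mkbound}
m_k'(\alpha)\le(\chi-1)\P[S_\alpha<k].
\end{equation}

\begin{lemma}\label{lem:mean}
Let $k\ge1$ and $\alpha,\beta\ge0$. Suppose that $t:=1+(\chi-1)(\beta-\alpha)$ lies in $[0,\chi]$. Then
\[
\frac{t\,m_k'(\alpha)}{\chi-1}\le1+m_{k-1}(\beta)-m_k(\alpha).
\]
\end{lemma}

\begin{proof}
The hypothesis implies $\beta\le\alpha+1$. Suppose first that $\beta\le\alpha$. Note that $1+m_{k-1}(\beta)-m_k(\beta)=\P[S_\beta<k]$. By concavity and \eqref{e:mkbound},
\[
m_k(\alpha)-m_k(\beta)\le(\alpha-\beta)(\chi-1)\P[S_\beta<k].
\]
So the right side of the claim is at least $t\,\P[S_\beta<k]\ge t\,\P[S_\alpha<k]$. By \eqref{e:mkbound} again, this is at least the left side.

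When $\beta=\alpha+1$ we have $t=\chi$, and the claim is an equality by \eqref{e:mk}. For $\beta\in[\alpha,\alpha+1]$ the left side is affine in $\beta$ and the right side is concave, so the claim follows from the two endpoints.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matched}(II)]
Apply \eqref{e:deriv} to $f(n)=\min(n,k)$. By Lemma \ref{lem:one} the difference in the integrand is at most $\chi$. Letting $k\to\infty$ gives $\E N(s)\le\lambda\chi\|g\|$. The first coordinate of $rs+x$ has integral at most $\|g\|+\|\psi\|$. Hence \eqref{e:deriv} also applies to $f(n)=n$, the value $f(\infty)$ being irrelevant.

Put $X(s):=\E N(s)/(\chi-1)$. We claim that for all states $s$ and all $k\ge0$,
\begin{equation}\label{e:claim2}
\E\min(N(s),k)\ge m_k(X(s)).
\end{equation}
Both sides vanish for $k=0$. Let $k\ge1$, assume the claim for $k-1$, and fix $s$. By Lemma \ref{lem:one},
\[
t(r,x):=1+\E N(rs+x)-\E N(rs)\in[0,\chi].
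\]
Put $v(r):=m_k(X(rs))$. We use \eqref{e:deriv}, and then Lemma \ref{lem:mean} with $\alpha=X(rs)$ and $\beta=X(rs+x)$:
\[
v'(r)=\lambda\int\frac{t(r,x)\,m_k'(X(rs))}{\chi-1}\,g(x)\d x
\le\lambda\int\big(1+m_{k-1}(X(rs+x))-v(r)\big)g(x)\d x .
\]
Since $v(0)=0$, Lemma \ref{lem:comp}, the induction hypothesis and \eqref{e:first} give
\[
m_k(X(s))\le\A_\lambda\big[1+\E\min(N(\cdot),k-1)\big](s)=\E\min(N(s),k).
\]
This proves \eqref{e:claim2}.

As $X(s_o)=1$, we get $\E\min(|C_o|,k)\ge\E\min(T_R,k)$ for all $k\ge1$. Both variables have mean $\chi$, so $\E(|C_o|-k)^+\le\E(T_R-k)^+$. On the positive integers, a convex function is an affine function plus a series in the functions $(n-k)^+$ with non-negative coefficients. The result follows by monotone convergence.
\end{proof}

Taking $f(n)=e^{I(R)n}$ and using \eqref{e:mgf}, we find that for $\lambda<\lambda_c$,
\begin{equation}\label{e:expmoment}
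\E_\lambda e^{I(R)|C_o|}\le1/R,\qquad\text{and so}\qquad\zeta(\lambda)\ge I(R).
\end{equation}

\subsection{The volume decay rate}

\begin{lemma}\label{lem:zeta}
If $\lambda<\lambda_c$, then $\zeta(\lambda)\le I(\lambda/\lambda_c)$.
\end{lemma}

\begin{proof}
Let $\lambda_0>\lambda_c$, $c_0:=\lambda/\lambda_0$ and $h:=I(c_0)>0$. Since $I$ is continuous, it suffices to show that $\E_\lambda e^{h|C_o|}=\infty$. As $c_0e^h=e^{c_0-1}$, we have
\begin{equation}\label{e:tangent}
t\le e^{t+c_0-1}-c_0=c_0(e^{h+t}-1)\qquad\text{for all }t\in\reals.
\end{equation}

Let $b>0$. Put $\Theta(s):=\P_{\lambda_0}[N(s)=\infty]$, $V:=e^{b\Theta}$ and $v(r):=V(rs)$. We use \eqref{e:deriv} at intensity $\lambda_0$, and then \eqref{e:tangent}:
\[
v'(r)=\lambda_0v(r)\int b\big(\Theta(rs+x)-\Theta(rs)\big)g(x)\d x
\le\lambda\int\big(e^hV(rs+x)-v(r)\big)g(x)\d x .
\]
By Lemma \ref{lem:comp}, $V(s)\le e^{-\lambda\|g\|}+e^h\A_\lambda V(s)$. Starting from $V\le e^b$ and using \eqref{e:first}, induction on $k$ gives
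\[
V(s)\le\E_\lambda\big[e^{hN(s)}\mathbf 1\{N(s)<k\}\big]+e^{b+hk}\,\P_\lambda[N(s)\ge k].
\]
Suppose that $\E_\lambda e^{hN(s_o)}<\infty$. At $s=s_o$ the last term then tends to zero as $k\to\infty$. Hence $e^{b\theta(\lambda_0)}\le\E_\lambda e^{hN(s_o)}$ for every $b$. This is impossible, because $\theta(\lambda_0)>0$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}(I)]
For $\lambda>\lambda_c$, Theorem \ref{thm:matched}(I) and \eqref{e:cons} give
\[
T_{\lambda/\lambda_c}\preceq T_{R(\lambda)}\preceq|C_o|.
\]
To reach $\lambda_c$, keep each Poisson point with probability $\lambda_c/\lambda$. If $|C_o|\ge n$, choose a connected set of $n$ vertices containing $o$. It survives the thinning with probability $(\lambda_c/\lambda)^{n-1}$. Therefore
\begin{equation}\label{e:thin}
\P_{\lambda_c}[|C_o|\ge n]\ge(\lambda_c/\lambda)^{n-1}\P_\lambda[|C_o|\ge n]
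\ge(\lambda_c/\lambda)^{n-1}\P[T_1\ge n].
\end{equation}
Now let $\lambda\downarrow\lambda_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matched}(III)]
We have just shown that $\chi(\lambda_c)\ge\E T_1=\infty$. Thus $R(\lambda_c)\ge1$, and Lemma \ref{lem:growth} applies to every $\lambda_0\ge\lambda_c$. This proves both assertions on $[\lambda_c,\infty)$.

For $\lambda<\lambda_c$, \eqref{e:expmoment} and Lemma \ref{lem:zeta} give $I(R(\lambda))\le I(\lambda/\lambda_c)$. Since $I$ is strictly decreasing on $(0,1]$, we obtain $R(\lambda)\ge\lambda/\lambda_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(II)]
The bound on $\zeta$ is Lemma \ref{lem:zeta}. If $f$ is non-decreasing and concave, apply Theorem \ref{thm:matched}(II) to $-f$ and then use Item (III):
\[
\E_\lambda f(|C_o|)\ge\E f(T_{R(\lambda)})\ge\E f(T_{\lambda/\lambda_c}).\qedhere
\]
\end{proof}

\section{Explicit bounds and the largest component}\label{sec:largest}

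\begin{proof}[Proof of Corollary \ref{cor:bounds}]
(a) By \eqref{e:borel} and Stirling's inequality,
\[
\sqrt{2\pi}\,\P[T_1=m]\ge m^{-3/2}e^{-1/(12m)}\ge m^{-3/2}\Big(1-\frac1{12m}\Big).
\]
On the other hand, $(1+t)^{-1/2}\le1-t/4$ for $t\in[0,1]$, so
\[
2\big(m^{-1/2}-(m+1)^{-1/2}\big)\le\frac1{m\sqrt{m+1}}\le m^{-3/2}\Big(1-\frac1{4m}\Big).
\]
Summing over $m\ge n$ gives $\P[T_1\ge n]\ge\sqrt{2/(\pi n)}$. Now apply Theorem \ref{thm:main}(I).

(b) Letting $n\to\infty$ in Theorem \ref{thm:main}(I) gives $\theta\ge\rho(c)$. Write $1-\rho(c)=e^{-2t}$. Then $c=2t/(1-e^{-2t})=te^t/\sinh t\le e^t$, so $1-\rho(c)\le c^{-2}$.

(c) Subtract $\theta=\rho(R)$ from both sides of the tail inequality in Theorem \ref{thm:matched}(I). This proves the first claim. By \eqref{e:borel}, $\P[T_R=n]=(1-\theta)\P[T_{R(1-\theta)}=n]$, and $R(1-\theta)<1$. Summing the first claim over $n$ gives the second.

(d) Use \eqref{e:expmoment}, Markov's inequality and Lemma \ref{lem:zeta}.
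\end{proof}

Part (a) is also a finite-size criterion. If $\P_\lambda[|C_o|\ge n]<\sqrt{2/(\pi n)}$ for a single value of $n$, then $\lambda<\lambda_c$.

We return to the SRGG. Let $L(t)$ be the order of the largest component of the RCM restricted to $[-t/2,t/2]^d$, and let $n_t:=\lambda t^d$. Suppose $\psi$ has bounded support. K\"upper and Penrose \cite[Theorems 2.7 and 5.1]{KP} prove the following as $t\to\infty$. If $\lambda<\lambda_c$, then $L(t)/\log t\to d/\zeta(\lambda)$ in probability. If $\lambda>\lambda_c$ and $\psi$ is also radially symmetric and decreasing, then $L(t)/t^d\to\lambda\theta(\lambda)$ in $\mathcal L^1$. We insert Corollary \ref{cor:bounds}(b) and (d), and the classical bound $|C_o|\preceq T_{\lambda\|\psi\|}$.

\begin{cor}[Largest component]
Under these hypotheses, with $c=\lambda/\lambda_c$, the limits in probability satisfy
\begin{align*}
\frac1{I(c)}&\le\lim_{t\to\infty}\frac{L(t)}{\log n_t}\le\frac1{I(1-1/\chi(\lambda))}&&\text{if }c<1,\\
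\rho(c)&\le\lim_{t\to\infty}\frac{L(t)}{n_t}\le\rho(\lambda\|\psi\|)&&\text{if }c>1.
\end{align*}
\end{cor}

In both lines the lower bound is exactly the corresponding limit for $G(n,c/n)$ \cite{ER}.

\section{Percolation on graphs}\label{sec:lattice}

We consider two discrete models, and assume in each case that $\lambda_c<\infty$.

In \emph{bond percolation}, $\mathcal V$ is a countably infinite set with a root $o$. The weights $J(x,y)=J(y,x)\ge0$ vanish on the diagonal, are invariant under a transitive group of permutations of $\mathcal V$, and satisfy $0<\sum_yJ(o,y)<\infty$. Each pair is open independently with probability $1-e^{-\lambda J(x,y)}$. This includes long-range models, and ordinary bond percolation on a locally finite transitive graph with $p=1-e^{-\lambda}$.

In \emph{site percolation}, each vertex of an infinite, locally finite, transitive graph is open independently with probability $1-e^{-\lambda}$. We condition the root to be open.

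\begin{theorem}
Theorems \ref{thm:main} and \ref{thm:matched} and Corollary \ref{cor:bounds} hold for both models.
\end{theorem}

\begin{proof}
The proofs used the RCM only through four facts: the identity in law $|C_o|=1+N(s_o)$; Lemma \ref{lem:first} and Lemma \ref{lem:one}, the latter for points $x$ with $g(x)>0$; the fact that passing from $s$ to $s+x$ increases $\|g\|$ by a bounded amount; and the first inequality in \eqref{e:thin}. We define states for which these remain true, with sums in place of integrals.

In both models a state includes a summable function $g\ge0$ on the vertices. Each vertex $x$ independently receives a Poisson$(\lambda g(x))$ number of \emph{sparks}, and the seeds are the vertices with at least one spark. The state $rs$ is obtained by multiplying $g$ by $r$.

For bond percolation, a state is a pair $(g,U)$ with $U\subset\mathcal V$ and $g$ supported on $U$. Let $N(s)$ count the vertices joined to a seed by an open path in $U$. Put $s_o:=(J(o,\cdot),\mathcal V\setminus\{o\})$. For $x\in U$, form $s+x$ by removing $x$ from $U$ and replacing $g$ by the restriction of $g+J(x,\cdot)$ to $U\setminus\{x\}$.

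For site percolation, a state is a pair $(g,U)$ with $g$ vanishing on $U$. Each vertex of $U$ is open with probability $1-e^{-\lambda}$. Let $N(s)$ count the seeds, together with the open vertices of $U$ that are joined to a seed through open vertices of $U$. In $s_o$, the function $g$ is the indicator of the neighbours of $o$, and $U$ consists of all other vertices except $o$. For $x\notin U$, form $s+x$ by setting $g(x)=0$, removing the neighbours of $x$ from $U$, and setting $g=1$ at the vertices so removed.

In each case $|C_o|$ has the law of $1+N(s_o)$, and inserting an extra spark at $x$ gives a count with the law of $1+N(s+x)$. Lemma \ref{lem:first} follows as before, by considering the spark with the largest mark.

For Lemma \ref{lem:one}, reveal the set $K$ counted by $N(s)$ and suppose it is finite. If $x\in K$, the extra spark changes nothing. Otherwise the vertices gained form the cluster of $x$ in the unexamined part of the graph. By independence and transitivity, their number is dominated by $|C_o|$.

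Passing to $s+x$ increases $\|g\|$ by at most $\sum_yJ(o,y)$, or by at most the degree. Finally, $(1-e^{-\lambda_cj})/(1-e^{-\lambda j})\ge\lambda_c/\lambda$ for $j>0$ and $\lambda>\lambda_c$. Applying this to the $n-1$ edges, or the $n-1$ non-root vertices, of an open tree containing $o$ gives the first inequality in \eqref{e:thin}.
\end{proof}

In particular, critical bond or site percolation on any infinite, locally finite, transitive graph with $p_c<1$ satisfies $\P[|C_o|\ge n]\ge\sqrt{2/(\pi n)}$ for all $n$.

\end{document}
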